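# The long-time behaviour of every critical-mass solution of the planar Keller–Segel equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every nonnegative $L^1$ solution of mass $8\pi$ of the parabolic-elliptic Keller–Segel equation in $\mathbb R^2$ approaches a steady state whose centre and scale are explicit functionals of the initial datum. No moment, entropy, symmetry or closeness assumption is made, and the constants are universal. We obtain a three-term expansion of the scale. We deduce necessary and sufficient conditions for infinite-time blow-up, boundedness, decay, and convergence to a given steady state.

## 1. Introduction

We study
$$u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad \nabla v=-\frac1{2\pi}\frac{x}{|x|^2}*u,\qquad u(0)=u_0\ge0,\qquad \int_{\mathbb R^2}u_0=8\pi. \tag{1.1}$$
The steady states are $U_{\lambda,\xi}(x)=8\lambda^2(\lambda^2+|x-\xi|^2)^{-2}$. Wei [W] proved that the solution is global for every such $u_0$.

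### Known results

Suppose first that $u_0$ has finite second moment. Let $x_c$ be its centre of mass and $I=\int|x-x_c|^2u_0$. Blanchet, Carrillo and Masmoudi [BCM] proved concentration in infinite time. The rate $\lambda\sim c(\log t)^{-1/2}$ was predicted formally in [CS]. Ghoul and Masmoudi [GM] constructed radially stable solutions with this rate. Dávila, del Pino, Dolbeault, Musso and Wei [DDDMW] obtained it for all data, radial or not, in a small weighted $C^1$ neighbourhood of one particular function.

The best previous result is due to Buseghin and Collot [BC1]. For every datum with finite second moment and every $\eta>0$, they prove
$$\|u-U_{\lambda,\xi}\|_1+\lambda^2\|u-U_{\lambda,\xi}\|_\infty\le Ct^{-1+\eta},\qquad |\xi-x_c|\le Ct^{-1/2+\eta},\qquad \lambda^2=\frac{I+o(1)}{8\pi\log t}, \tag{1.2}$$
with $C=C(u_0,\eta)$.

For infinite second moment, the known results concern special classes of data. Data with finite free energy and finite entropy relative to a steady state converge to a steady state [BCC], and approach the family of steady states at rate $t^{-1/16}$ [CF, C]. Further sufficient conditions for convergence or boundedness are in [LNY1, NY]. Oscillating solutions were constructed in [NS, LNY2].

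### New results

Put
$$g_\tau(x)=e^{-|x|^2/4\tau},\qquad h_\tau=1-g_\tau,\qquad \phi_\tau(x)=4\tau h_\tau(x)=\int_0^{|x|^2}e^{-r/4\tau}\,dr .$$
Then $\phi_\tau\asymp\min(|x|^2,\tau)$. As $\tau$ increases, $\phi_\tau$ increases and $\phi_\tau/\tau$ decreases. Define the *truncated variance*
$$V(t)=\min_{a\in\mathbb R^2}\int u_0(x)\,\phi_t(x-a)\,dx .$$
Let $a(t)$ be any minimizer, that is, any maximum point of $e^{t\Delta}u_0$. For every $u_0$, the function $V$ is nondecreasing and $\varepsilon(t):=V(t)/t$ decreases to $0$. Set
$$L(t)=\log\frac1{\varepsilon(t)},\qquad H(t)=\int_0^1\frac{1-V(rt)/V(t)}{1-r}\,dr\in[0,1].$$
Define the scale of the solution by $\|u(t)\|_\infty=8/\lambda(t)^2$, and let $\gamma$ be Euler's constant.

**Theorem 1.** *Let $u$ solve (1.1), with $u_0\in L^1(\mathbb R^2)$ otherwise arbitrary.*

*(a) For every $\eta>0$ there is $\varepsilon_\eta>0$, independent of $u_0$, such that whenever $\varepsilon(t)\le\varepsilon_\eta$ there is a point $\xi(t)$ with*
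$$\|u(t)-U_{\lambda(t),\xi(t)}\|_1+\lambda(t)^2\|u(t)-U_{\lambda(t),\xi(t)}\|_\infty\le\varepsilon(t)^{1-\eta},\qquad \frac{|\xi(t)-a(t)|}{\lambda(t)}\le\varepsilon(t)^{1/2-\eta}.$$

*(b) Whenever $L=L(t)$ exceeds an absolute constant,*
$$\frac{V(t)}{8\pi\lambda(t)^2}=L+\log L+\log(32\pi)-\gamma-H(t)+O\Big(\frac{\log L}{L}\Big), \tag{1.3}$$
*with an absolute implied constant.*

**Corollary 2.** *If $u_0$ has finite second moment, then (1.2) holds and $u(t)/U_{\lambda(t),x_c}\to1$ uniformly on $|x|\le t^{1/5}$. If also $\int|x|^2\log(2+|x|)u_0<\infty$, as for all data in [DDDMW], then*
$$\frac{I}{8\pi\lambda(t)^2}=\log t+\log\log t+\log\frac{32\pi}{I}-\gamma+o(1). \tag{1.4}$$

**Corollary 3.** *Let $m(R)=\int\min(|x|^2,R^2)\,u_0$. As $t,R\to\infty$:*

1. *$\|u(t)\|_\infty\to\infty$ if and only if $m(R)/\log R\to0$.*
2. *$\|u(t)\|_\infty$ stays bounded if and only if $\liminf m(R)/\log R>0$.*
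3. *$\|u(t)\|_\infty\to0$ if and only if $m(R)/\log R\to\infty$.*
4. *$u(t)\to U_{\ell,z}$ in $L^1$ if and only if $m(R)/\log R\to16\pi\ell^2$ and $z=x_c$.*
5. *If $\int_{|x|>R}u_0\sim AR^{-\alpha}$ with $A>0$ and $0<\alpha<2$, then*
$$\lambda(t)^2\sim\frac{A\,\Gamma(1-\alpha/2)\,(4t)^{1-\alpha/2}}{4\pi\alpha\log t}.$$

Thus Theorem 1 contains the main theorems of [DDDMW] and [BC1], including the rates. It removes the moment hypothesis and makes the estimates uniform in the datum. To my knowledge, the correction terms in (1.4) had not been established even for radial data.

### Method and credit

We test the equation against backward Gaussians, as in Wei's monotonicity formula [W]. This gives an almost sharp bound on $\|u\|_\infty$ (Section 3) and a Volterra equation for $\lambda^2$ (Section 5). An equation with the same memory kernel $1/(t-s)$ governs the approximate solution in [DDDMW].

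The shape of $u$ (Section 4) comes from three tools:

- a localized free energy;
- the classical holomorphic quantity $v_{zz}-\frac12v_z^2$ of Liouville's equation (see [CW]);
- a computation of Bakry–Émery type, which uses the spectrum of $S^2$ as in [DDDMW].

## 2. Preliminaries

We use the following facts from [W] and [BC2]. The mild solution of (1.1) is unique and global, lies in $C([0,\infty);L^1)$, and conserves mass. For $t>0$, both $u$ and $\nabla v$ are smooth, and $u\in C((0,\infty);W^{k,1}\cap W^{k,\infty})$ for all $k$. By the strong maximum principle, $u>0$ for $t>0$.

Until Section 6, the constants $C,c$ and those in $O(\cdot)$ are absolute. We often use
$$\sup_x\int\frac{|f(y)|}{|x-y|}\,dy\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2}. \tag{2.1}$$

Since the mass is $8\pi$, the usual symmetrization gives, for $\varphi$ bounded with bounded derivatives,
$$\frac d{dt}\int u\varphi=\frac1{16\pi}\iint u(x)u(y)\Big[(\varphi_t+\Delta\varphi)(x)+(\varphi_t+\Delta\varphi)(y)-4\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2}\Big]. \tag{2.2}$$
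If $\varphi$ is time independent and equals $|x|^2$ or $x_i$ on $B_R$, the bracket vanishes on $B_R\times B_R$. In that case
$$\Big|\frac d{dt}\int u\varphi\Big|\le C\|D^2\varphi\|_\infty\int_{|x|>R}u. \tag{2.3}$$

Define the symmetric kernel and quadratic form
$$k_\tau(x,y)=\frac{(h_\tau(y)x-h_\tau(x)y)\cdot(x-y)}{|x-y|^2},\qquad q_\tau[f]=\frac1{2\pi}\iint k_\tau(x,y)f(x)f(y).$$

**Lemma 2.1.** *We have*
$$\frac d{d\tau}\int u(t-\tau)\phi_\tau=q_\tau[u(t-\tau)],\qquad\text{hence}\qquad\int u_0\phi_t=\int_0^tq_{t-s}[u(s)]\,ds. \tag{2.4}$$
*Moreover*
$$|k_\tau(x,y)|\le3\sqrt{h_\tau(x)h_\tau(y)}, \tag{2.5}$$
$$4\tau k_\tau(x,y)=2\frac{(x\wedge y)^2}{|x-y|^2}-x\cdot y+O(R^4/\tau)\qquad(x,y\in B_R). \tag{2.6}$$

*Proof.* Write $h=h_\tau$. We have $\nabla\phi_\tau=2x(1-h)$ and $(\Delta-\partial_\tau)\phi_\tau=4-8h$. With these, the bracket in (2.2) equals $-8k_\tau$. This gives (2.4), since $\phi_\tau\to0$ uniformly as $\tau\to0$. Next,
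$$k_\tau=h(y)-(h(x)-h(y))\frac{y\cdot(x-y)}{|x-y|^2}.$$
The function $\sqrt{h(x)}/|x|$ decreases in $|x|$. So for $|y|<|x|$,
$$|y|\,\frac{\sqrt{h(x)}-\sqrt{h(y)}}{|x|-|y|}\le\sqrt{h(y)},$$
and (2.5) follows.

Replacing $4\tau h$ by $|x|^2$ in $4\tau k_\tau$ gives the main term of (2.6). On $B_R$, the difference $4\tau h-|x|^2$ is $O(R^4/\tau)$ and has gradient $O(R^3/\tau)$. This gives the error term. ∎

**Normalization.** Theorem 1 is invariant under translations and under the scaling $u\mapsto\ell^2u(\ell x,\ell^2t)$. Taking $\ell^2=V(t)$, we may assume that the time under consideration is $T=1/\varepsilon(t)$ and that
$$V(T)=1,\qquad a(T)=0 .$$
We then call $u$ *normalized*, and we always take $T$ large. For a normalized solution, $V(s)$ lies between $1$ and $s/T$.

Fix a smooth radial nonincreasing $\zeta_0$, equal to $1$ on $B_1$ and supported in $B_2$. Put
$$\zeta(x)=\zeta_0(x/\sqrt T),\qquad\rho(x)=1+\min(|x|,\sqrt T).$$
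By (2.5),
$$|k_\tau(x,y)|\le3\min\big(1,\rho(x)\rho(y)/\tau\big)\qquad(\tau\le T). \tag{2.7}$$

**Lemma 2.2.** *Let $u$ be normalized, $0\le s\le4T$ and $1\le R\le\sqrt T$. Then*
$$\int\rho^2u(s)\le C,\qquad\Big|\int x\zeta u(s)\Big|\le\frac C{\sqrt T},\qquad\Big|\int_{B_R}xu(s)\Big|+\int_{|x|>R}\rho u(s)\le\frac CR. \tag{2.8}$$
*In particular $\int_{B_{R_0}}u(s)\ge7\pi$ for an absolute $R_0$, and $\lambda(s)\le C$. If $\|u(s)-U_{\ell,\xi}\|_1\le\pi$, then*
$$c\lambda(s)\le\ell\le C,\qquad|\xi|\le C/R+R\,\|u(s)-U_{\ell,\xi}\|_1. \tag{2.9}$$

*Proof.* Take $\varphi\asymp\min(|x|^2,T)$, equal to $|x|^2$ on $B_{\sqrt T}$, with $|D^2\varphi|\le C$. By (2.3), $|\frac d{ds}\int u\varphi|\le\frac CT\int u\varphi$. Gronwall's lemma gives the first bound.

Minimality of $a=0$ gives $\int xg_Tu_0=0$. Also $|x(\zeta-g_T)|\le C\rho^2/\sqrt T$, so the second bound holds at $s=0$. It persists because (2.3) gives $|\frac d{ds}\int x\zeta u|\le CT^{-3/2}$. The third bound follows from the first two.

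Under the last hypothesis, $U_{\ell,\xi}$ has mass at least $6\pi$ in $B_{R_0}$, so $\ell+|\xi|\le C$. Also $u(s)$ has mass at least $3\pi$ in $B_\ell(\xi)$, so $\ell\ge c\lambda(s)$. Finally $8\pi\xi=\int_{B_R}xU_{\ell,\xi}+O(1/R)$, and we compare with (2.8). ∎

## 3. An almost sharp bound on the density

Fix $t>0$. For $0<\tau\le t$ put
$$G_a(\tau)=\int u(x,t-\tau)\,g_\tau(x-a)\,dx,\qquad S(\tau)=\max_aG_a(\tau).$$

**Lemma 3.1.** *For every $\nu>0$ there is $C_\nu$ such that $S(\tau)\le8\pi-\nu$ implies $\|u(t)\|_\infty\le C_\nu/\tau$.*

*Proof.* Translate so that $a=0$, and drop the subscripts. We have $\int u\phi_\tau=4\tau(8\pi-G)$ and
$$2k=h(x)+h(y)-(h(x)-h(y))\frac{|x|^2-|y|^2}{|x-y|^2}.$$
So (2.4) becomes Wei's monotonicity formula:
$$16\pi\tau G'=\iint u(x)u(y)(h(x)-h(y))\frac{|x|^2-|y|^2}{|x-y|^2}\ge\iint u(x)u(y)(h(x)-h(y))\frac{|x|-|y|}{|x|+|y|}\ge0. \tag{3.1}$$

*Step 1: small $S$.* By (3.1),
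$$G-\tau G'\le\frac1{4\pi}\iint u(x)u(y)\frac{|x|g(x)}{|x|+|y|}.$$
Scale to $\tau=1$. Every unit disc has mass at most $CS$, so $\int(1+|x|)gu\le CS$. With $R=(8\pi/S)^{1/3}$,
$$\int\frac{|x|\,u(y)}{|x|+|y|}\,dy\le CR^2S+\frac{8\pi|x|}R\le CS^{1/3}(1+|x|).$$
Hence $G_a-\tau G_a'\le C_0S^{4/3}$ for all $a$ and $\tau$. Integrating, for $\tau\le\tau_0$,
$$\frac{S(\tau)}\tau\le Y(\tau):=\frac{S(\tau_0)}{\tau_0}+C_0\int_\tau^{\tau_0}\frac{S(\sigma)^{4/3}}{\sigma^2}\,d\sigma .$$
Thus $(Y^{-1/3})'\le\frac13C_0\tau^{-2/3}$, and so $Y(\tau)^{-1/3}\ge\tau_0^{1/3}(S(\tau_0)^{-1/3}-C_0)$. As $\tau\to0$, $G_a(\tau)/\tau\to4\pi u(a,t)$. Therefore
$$S(\tau_0)\le\nu_0:=(1+C_0)^{-3}\quad\Longrightarrow\quad\|u(t)\|_\infty\le1/\tau_0 .$$

*Step 2: intermediate values.* We claim that there is $c_\nu>0$ such that
$$\nu\le G(\tau)\le G(2\tau)\le8\pi-\nu\quad\Longrightarrow\quad G(2\tau)\ge G(\tau)+c_\nu .$$
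Since $\sqrt h/|x|$ decreases,
$$(h(x)-h(y))\frac{|x|-|y|}{|x|+|y|}\ge\big(\sqrt{h(x)}-\sqrt{h(y)}\big)^2\ge\tfrac14(g(x)-g(y))^2 .$$
So (3.1) gives $\int u\,(g-G/8\pi)^2\le4\tau G'$.

Suppose the claim fails. After scaling, there are solutions $u_n$ and times $t_n$ with $G_n\to8\pi e^{-b/4}$ uniformly on $[1,2]$, for some $b\in(0,\infty)$. Along a subsequence, for almost every $\tau\in[1,2]$, all the mass of $u_n(t_n-\tau)$ concentrates on the circle $|x|^2=b\tau$.

Take $\varphi\in C_c^\infty$ equal to $|x|^2$ where $|x|^2\le3b$. Then $\int u_n(t_n-\tau)\varphi\to8\pi b\tau$ for almost every $\tau$. By (2.3), the total variation of these functions on $[1,2]$ tends to zero. This contradiction proves the claim.

To finish, assume $\nu\le\nu_0$. If $S(\tau)\le8\pi-\nu$, Step 2 gives $G_a(2^{-n}\tau)<\nu$ for all $a$, where $n=\lceil8\pi/c_\nu\rceil$. Now apply Step 1. ∎

**Lemma 3.2.** *If $u$ is normalized, then*
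$$\min_a\int u(x,T/2)\,\phi_{T/2}(x-a)\,dx\ge1-C\frac{\log\log T}{\log T}.$$

*Proof.* Let $R=\log T$ and
$$Q(s)=\frac1{4\pi}\iint_{B_R\times B_R}\frac{(x\wedge y)^2}{|x-y|^2}u(x,s)u(y,s)\ge0 .$$
By (2.6)–(2.8), for $s\le T$,
$$\tau q_\tau[u(s)]=Q(s)+O(1/R)\quad(R^5\le\tau\le T),\qquad|q_\tau[u(s)]|\le\frac C{1+\tau}\quad(\tau\le T).$$
For $R^5\le t\le T$ we have $\int u_0\phi_t\le1$, so (2.4) gives
$$\int_0^{t-R^5}\frac{Q(s)}{t-s}\,ds\le C\log R .$$
Integrate over $t\in[R^5,T]$ and use $Q\ge0$. This yields $\int_0^{T/2}Q\le CT\log R/\log T$. Let $f(a)$ be the integral in the statement. By (2.4),
$$1-f(0)=\int_0^{T/2}q_{T-s}[u(s)]\,ds\le C\frac{\log R}{\log T}.$$

It remains to move the centre. Since $f(0)\le C$ and $B_{R_0}$ carries mass at least $7\pi$, the minimum of $f$ is attained in a fixed ball. On that ball $D^2f=16\pi\,\mathrm{Id}+O(1/T)\ge0$, because $|D^2\phi_\tau-2\,\mathrm{Id}|\le Ch_\tau$. By (2.8), $|\nabla f(0)|\le CT^{-1/2}$. Hence $\min f\ge f(0)-CT^{-1/2}$. ∎

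**Proposition 3.3.** *For every $\eta>0$ there is $C_\eta$ such that $t\|u(t)\|_\infty\le C_\eta\,\varepsilon(t)^{-1-\eta}$ for all solutions and all $t>0$.*

*Proof.* Let
$$\Psi(\tau)=4\tau(8\pi-S(\tau))=\min_a\int u(x,t-\tau)\phi_\tau(x-a)\,dx,$$
so that $\Psi(t)=V(t)$. Fix $\theta\in(0,1)$. Apply Lemma 3.2 to the solution started at time $t-\tau$. It gives $\nu=\nu(\theta)>0$ such that $\Psi(\tau)\le4\nu\tau$ implies $\Psi(\tau)\le2^\theta\Psi(\tau/2)$.

Let $\tau_j=2^{-j}t$, and let $j\ge0$ be the first index with $\Psi(\tau_j)>4\nu\tau_j$. It exists because $S(0+)=0$. Then
$$V(t)\le2^{j\theta}\Psi(\tau_j)\le32\pi\,2^{-j(1-\theta)}t .$$
Lemma 3.1 gives $t\|u(t)\|_\infty\le C_\nu2^j\le C_\nu(32\pi/\varepsilon(t))^{1/(1-\theta)}$. ∎

## 4. The shape of the solution

In Sections 4 and 5, $u$ is normalized. We write $A\lessapprox B$ if for every $\eta>0$ there is $T_\eta$, independent of the solution, such that $A\le T^\eta B$ for $T\ge T_\eta$. We write $A=\tilde O(B)$ if $|A|\lessapprox B$. By Proposition 3.3, $\|u(s)\|_\infty\lessapprox1$ on $[T/32,4T]$.

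Identify $x$ with $z\in\mathbb C$, let $\Omega=B_{2\sqrt T}$, and set
$$v(x)=\frac1{2\pi}\int\log\frac{|y|}{|x-y|}\,u(y)\,dy,\qquad w=e^{-v/2},\qquad J=\nabla u-u\nabla v,\qquad\Theta=v_{zz}-\tfrac12v_z^2 .$$
Then $v(0)=0$ and $u_s=\nabla\cdot J$. Direct computation gives
$$u=2\Delta\log w,\qquad w_{zz}=-\tfrac12\Theta w,\qquad|\Theta_{\bar z}|=\tfrac18|J|. \tag{4.1}$$

**Lemma 4.1.** *For $s\in[T/16,4T]$ and each fixed $k\ge0$,*
$$|\nabla^ku|\lessapprox\rho^{-4-k},\qquad|\nabla^{k+1}v|\lessapprox\rho^{-1-k},\qquad\int_{|x|>\sqrt T}|\nabla^ku|\lessapprox T^{-1-k/2}. \tag{4.2}$$
*Moreover $\rho^2\lessapprox w\lessapprox\rho^2$ on $\Omega$, and $|\Theta|\lessapprox T^{-2}$ on $|x|=3\sqrt T$.*

*Proof.* By (2.8), the disc $B_{\rho(x)/4}(x)$ has mass at most $C\rho(x)^{-2}$. Use (2.1) on this disc and the trivial bound outside it. This gives $|\nabla v|\lessapprox1/\rho$ on $[T/32,4T]$.

Fix $\eta>0$ and put $r=T^{-\eta}\rho(x)$. Rescale $B_r(x)\times(s-r^2,s]$ to the unit cylinder. There the rescaled solution satisfies $|\nabla\tilde v|\le1$, and
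$$M:=\iint\tilde u=r^{-2}\int_{s-r^2}^s\int_{B_r(x)}u\le C\rho(x)^{-2}.$$
The local boundedness and Hölder estimates for linear parabolic equations bound $\tilde u$ in $C^\alpha$ by $CM$ on a smaller cylinder. Now alternate interior Schauder estimates in the space variables, for $-\Delta\tilde v=\tilde u$ and for the equation of $\tilde u$. We obtain
$$|\nabla^ku(x,s)|\le C_kMr^{-2-k},\qquad|\nabla^{k+1}v(x,s)|\le C_kr^{-1-k}.$$
This proves the first two bounds in (4.2). The third follows by integrating $M$ over $|x|>\sqrt T$, where $r$ is constant.

For $x\in\Omega$ and all $y$,
$$\frac{|x-y|}{\rho(x)|y|}\le1+\frac2{|y|},\qquad\frac{\rho(x)|y|}{|x-y|}\le4\rho(y)+\frac{4\rho(y)^2}{|x-y|}.$$
By (2.1), (2.8) and (4.2), both right sides have integral $\lessapprox1$ against $u(y)\,dy$. Jensen's inequality for the probability measure $u\,dy/8\pi$ gives $(\rho^4e^v)^{\pm1}\lessapprox1$. This is the bound on $w$.

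Finally let $|z|=3\sqrt T$. In the formula $v_z=-\frac1{4\pi}\int\frac{u(y)}{z-y}\,dy$, split $u=\zeta u+(1-\zeta)u$. For the first part use
$$\frac1{z-y}=\frac1z+\frac y{z^2}+\frac{y^2}{z^2(z-y)}$$
and (2.8). For the second use (2.1) and (4.2). We get $v_z=-2/z+\tilde O(T^{-3/2})$ and $v_{zz}=2/z^2+\tilde O(T^{-2})$. The leading terms cancel in $\Theta$. ∎

We measure the flux by the smooth positive function $\delta$ defined by
$$\delta(s)^2=T^{-2}+\int\zeta^2w^2|J|^2 .$$

**Lemma 4.2.** *Fix $\beta>0$. Suppose $s\in[T/16,4T]$ and $\delta(s)\le T^{-\beta}$. Then there are a positive quadratic polynomial $p$ and a steady state $U=U_{\ell,\xi}=u(0,s)/p^2$ such that*
$$|p/w-1|\lessapprox\delta,\quad|u-U|\lessapprox\delta\rho^{-2}\quad\text{on }\Omega,\qquad\|u-U\|_1+\|u-U\|_\infty\lessapprox\delta .$$
*Moreover $|\xi|\le C$ and $1\lessapprox\ell\le C$.*

*Proof.* If $f$ is supported in $B_{3\sqrt T}$, splitting the integral at $|x-y|=1/T$ gives
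$$\sup_x\int\frac{|f(y)|}{|x-y|}\,dy\le C\sqrt{\log T}\,\|f\|_2+\frac CT\|f\|_\infty. \tag{4.3}$$
Since $|J|\lessapprox\rho^{-5}$, we have $\|\rho^2J\|_{L^2(B_{3\sqrt T})}\lessapprox\delta$.

Apply the Cauchy–Pompeiu formula on $B_{3\sqrt T}$ to $\Theta$ and to $z^2\Theta$, at points of $\Omega$. The boundary terms are $\tilde O(1/T)$ by Lemma 4.1. The area terms are $\tilde O(\delta)$ by (4.1) and (4.3). So $|\Theta|\lessapprox\delta\rho^{-2}$ on $\Omega$. Since $(\Delta w)_z=-2(\Theta w)_{\bar z}$, it follows that on $\Omega$
$$|w_{zz}|\lessapprox\delta,\qquad|\nabla\Delta w|\lessapprox\rho^2|J|+\delta/\rho .$$

On a disc, the oscillation of a function $f$ is at most $C\sup_x\int|\nabla f(y)|\,|x-y|^{-1}dy$. By (4.3), the oscillation of $\Delta w$ on $\Omega$ is therefore $\tilde O(\delta)$. The trace-free part of $D^2w$ is controlled by $w_{zz}$. Hence the polynomial
$$p(x)=1+\nabla w(0)\cdot x+\tfrac14\Delta w(0)|x|^2$$
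satisfies $|\nabla^k(w-p)|\lessapprox\delta\rho^{2-k}$ on $\Omega$ for $k\le2$. By Lemma 4.1, $|\nabla^k(p/w-1)|\lessapprox\delta\rho^{-k}$ for $k\le2$.

The function $2(p\Delta p-|\nabla p|^2)$ is constant. By (4.1), its value at $0$ is $u(0,s)>0$. So $p$ is a positive multiple of $\ell^2+|x-\xi|^2$ for some $\ell>0$ and $\xi$, and
$$U_{\ell,\xi}=2\Delta\log p=u(0,s)/p^2 .$$
Thus $|u-U|=2|\Delta\log(p/w)|\lessapprox\delta\rho^{-2}$ on $\Omega$. As the masses are equal,
$$\|u-U\|_1\le2\int_\Omega|u-U|+2\int_{\Omega^c}u\lessapprox\delta .$$
The bounds on $\ell$ and $\xi$ follow from (2.9). Outside $\Omega$, both $u$ and $U$ are $\tilde O(T^{-2})$, which completes the $L^\infty$ bound. ∎

**Lemma 4.3.** $\displaystyle\int_{T/8}^{2T}\delta^2\,ds\lessapprox T^{-1}$.

*Proof.* Consider the localized free energy
$$\mathcal E[f]=\int\zeta^2f\log f+\frac1{4\pi}\iint\log|x-y|\,(\zeta^2f)(x)\,(\zeta^2f)(y).$$
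Let $\mathcal E_*$ be the same expression for $f=U_{\ell,\xi}$ with $\zeta$ replaced by $1$. It does not depend on $\ell$ or $\xi$. Put $E(s)=\mathcal E[u(s)]-\mathcal E_*$ for $s\in[T/16,4T]$.

Let $f,\tilde f$ be densities of mass $8\pi$ bounded by $T$. Then $\int_\Omega|\log|x-y||f(y)\,dy\le C\log T$ for $x\in\Omega$. Also $|a\log a-b\log b|\le C(|a-b|+T^{-2})\log T$ for $a,b\in[0,T]$. Hence
$$|\mathcal E[f]|\le C\log T,\qquad|\mathcal E[f]-\mathcal E[\tilde f]|\le C(\|f-\tilde f\|_1+T^{-1})\log T .$$
For $U$ as in Lemma 4.2, the explicit tail gives $\mathcal E[U]-\mathcal E_*=\tilde O(1/T)$. So $|E|\lessapprox\delta$ when $\delta\le T^{-\beta}$. Otherwise $|E|\lessapprox1\le T^\beta\delta$. As $\beta$ is arbitrary, $|E|\lessapprox\delta$ always.

Let $v_1=-\frac1{2\pi}\log|\cdot|*(\zeta^2u)$. Then $E'=\int\zeta^2(\nabla\cdot J)(1+\log u-v_1)$. Integration by parts and Young's inequality give
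$$E'\le-\frac12\int\zeta^2\frac{|J|^2}u+\int\zeta^2u|\nabla(v-v_1)|^2+4\int|\nabla\zeta|^2u\,(1+\log u-v_1)^2 .$$
By (2.1) and (4.2), the last two terms are $\tilde O(T^{-2})$. Also $uw^2\lessapprox1$ on $\Omega$. So for each $\eta>0$ and large $T$,
$$|E|\le T^\eta\delta,\qquad E'\le-T^{-\eta}\delta^2+T^{\eta-2}. \tag{4.4}$$

Wherever $|E|\ge2T^{2\eta-1}$, (4.4) gives $E'<0$ and $(1/E)'\ge\frac12T^{-3\eta}$. Suppose this condition holds at some $s\in[T/8,2T]$. If $E(s)>0$, it persists backward to $T/16$. If $E(s)<0$, it persists forward to $4T$. In either case, integrating $(1/E)'$ gives $|E(s)|\le32T^{3\eta-1}$.

Thus $|E|\lessapprox1/T$ on $[T/8,2T]$. Integrating the second inequality in (4.4) proves the lemma. ∎

**Lemma 4.4.** *If $s\in[T/16,4T]$ and $\delta(s)\le T^{-1/2}$, then $\delta'(s)\lessapprox\delta(s)^2$.*

*Proof.* Put $j=\zeta J$, $Z=\nabla\cdot j$ and $\psi=-\frac1{2\pi}\log|\cdot|*Z$. Then $\|j\|_1+\|\rho^2j\|_2\lessapprox\delta$, and
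$$\|\nabla\psi\|_2^2=\int Z\psi=-\int j\cdot\nabla\psi .$$
So $\|\nabla\psi\|_2\lessapprox\delta$. By (4.3), also $\|\psi\|_\infty\lessapprox\delta$.

By (4.2), the function $u_s-Z=\nabla\cdot((1-\zeta)J)$ is $\tilde O(T^{-2})$ in $L^1$ and $\tilde O(T^{-3})$ in $L^\infty$. Then (2.1) gives $|\nabla v_s-\nabla\psi|\lessapprox T^{-5/2}$. Since $v_s(0)=0$, we get $|v_s|\lessapprox\delta$ on $\Omega$.

Differentiating the definition of $J$ gives
$$j_s=\nabla Z-Z\nabla v-\zeta u\nabla v_s+\mathcal R .$$
The commutator $\mathcal R$ is supported in $\sqrt T\le|x|\le2\sqrt T$ and is $\tilde O(T^{-7/2})$ there. Hence $\|w\mathcal R\|_2\lessapprox T^{-2}\le\delta^2$. Since $w^2(\nabla Z-Z\nabla v)=\nabla(w^2Z)$, we obtain
$$\delta\delta'=\int w^2j\cdot j_s-\frac12\int v_sw^2|j|^2=-\int w^2Z^2-\int\zeta uw^2\,j\cdot\nabla\psi+\tilde O(\delta^3). \tag{4.5}$$

Take $p$ and $U$ from Lemma 4.2, and put $b=u(0,s)=Up^2\lessapprox1$. On $\Omega$ we have $|\zeta uw^2-b|\lessapprox\delta\rho^2$; where $\zeta\ne1$ this holds because $\delta\rho^2\ge1$. Therefore
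$$-\int\zeta uw^2\,j\cdot\nabla\psi=b\|\nabla\psi\|_2^2+\tilde O(\delta^3).$$

Under stereographic projection, $U\,dx$ is twice the area measure of $S^2$, whose first nonzero eigenvalue is $2$. So $\int U(\psi-\bar\psi)^2\le\|\nabla\psi\|_2^2$, where $\bar\psi$ is the mean of $\psi$ for $U\,dx$. Since $\int Z=0$, Cauchy–Schwarz gives $\|\nabla\psi\|_2^2\le\int Z^2/U$. Consequently
$$\int w^2Z^2\ge b\,\inf_\Omega(w/p)^2\int\frac{Z^2}U\ge b\|\nabla\psi\|_2^2-\tilde O(\delta^3).$$
Inserting both estimates in (4.5) gives $\delta\delta'\lessapprox\delta^3$. ∎

**Proof of Theorem 1(a).** Fix a small $\eta>0$ and $s\in[T/4,T]$. By Lemma 4.3 there is $s_0\in[s-T^{1-4\eta},s]$ with $1/\delta(s_0)\ge T^{1-3\eta}$. By Lemma 4.4, $(1/\delta)'\ge-T^{\eta/2}$ as long as $\delta\le T^{-1/2}$. By continuity, $1/\delta\ge\frac12T^{1-3\eta}$ on $[s_0,s]$. Hence
$$\delta\lessapprox1/T\qquad\text{on }[T/4,T]. \tag{4.6}$$

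Lemma 4.2 now shows that $u(T)-U_{\ell,\xi}$ is $\tilde O(1/T)$ in $L^1\cap L^\infty$. Comparing sup norms gives $\ell/\lambda(T)=1+\tilde O(1/T)$, so we may replace $\ell$ by $\lambda(T)$. By (2.9) with $R=\sqrt T$, we have $|\xi|\lessapprox T^{-1/2}$. Since $1\lessapprox\lambda(T)\le C$, undoing the normalization gives (a). ∎

## 5. The law of the scale

Put $\mu=\lambda^2$, $L=\log T$ and $N=\sqrt T$. We know that $\mu\le C$ on $(0,T]$ and $|\log\mu|=o(L)$ on $[T/4,T]$. All $o(\cdot)$ terms in this section are uniform in the solution.

**Lemma 5.1.** *Let $F(t)=\frac1{8\pi}\int u_0\phi_t$. For $T/3\le t\le T$,*
$$F(t)=\mu(t)\Big(\log\frac{4N}{\mu(t)}-\gamma\Big)+\int_0^{t-N}\frac{\mu(s)}{t-s}\,ds+O(T^{-1/9}). \tag{5.1}$$

*Proof.* *Step 1: a fixed centre.* For $T^{3/4}\le s\le T$ we have $1/T\le\varepsilon(s)\le1/s$. Theorem 1(a) gives $\|u(s)-U_{\lambda(s),\xi(s)}\|_1\lessapprox1/s$. Then (2.9) with $R=\sqrt s$ gives $|\xi(s)|\lessapprox s^{-1/2}$. Proposition 3.3 gives $1/\mu(s)\lessapprox T/s$. Since $\|U_{\lambda,\xi}-U_{\lambda,0}\|_1\le C|\xi|/\lambda$,
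$$\|u(s)-U_{\lambda(s),0}\|_1\lessapprox T^{-1/4}\qquad(T^{3/4}\le s\le T). \tag{5.2}$$

*Step 2: freezing the scale.* By (4.6), $|\frac d{ds}\int u\zeta_0|=|\int J\cdot\nabla\zeta_0|\lessapprox1/T$ on $[T/4,T]$. On the other hand,
$$\int U_{\lambda,0}\,\zeta_0=8\pi+8\pi\int_1^2\frac\mu{\mu+r^2}\,\zeta_0'(r)\,dr$$
has $\mu$-derivative at most $-c$ for $\mu\le C$. With (5.2), this gives $|\mu(s)-\mu(t)|\lessapprox T^{-1/4}$ for $t-N\le s\le t$. Hence
$$\|u(s)-U_{\lambda(t),0}\|_1\lessapprox T^{-1/4}\qquad(t-N\le s\le t). \tag{5.3}$$

*Step 3: the form $q_\tau$ on steady states.* We have $\int U_{\lambda,0}\phi_\tau=8\pi\mu\Lambda(\tau/\mu)$, where
$$\Lambda(\tau)=\int_0^\infty\frac{e^{-r/4\tau}}{1+r}\,dr=e^{1/4\tau}E_1(1/4\tau)$$
and $E_1$ is the exponential integral. Applying (2.4) to the stationary solution gives $q_\tau[U_{\lambda,0}]=8\pi\Lambda'(\tau/\mu)$. For $\tau\ge1$,
$$\Lambda(\tau)=\log4\tau-\gamma+O(\tau^{-1/2}),\qquad\Lambda'(\tau)=\frac1\tau-\frac{\Lambda(\tau)}{4\tau^2}=\frac1\tau+O(\tau^{-3/2}).$$

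*Step 4: substitution.* Let $U=U_{\ell,0}$ with $\ell\le C$. Then $\int\rho^2(u(s)+U)\le C\log T$. By (2.7) and Cauchy–Schwarz,
$$|q_\tau[u(s)]-q_\tau[U]|\lessapprox\frac{\|u(s)-U\|_1^{1/2}}{1+\tau}\qquad(\tau\le T).$$
Split $F(t)=\frac1{8\pi}\int_0^tq_{t-s}[u(s)]\,ds$ into three ranges.

- On $[t-N,t]$, (5.3) gives the contribution $\mu(t)\Lambda(N/\mu(t))+\tilde O(T^{-1/8})$.
- On $[T^{3/4},t-N]$, (5.2) gives the integrand $(\mu(s)+\tilde O(T^{-1/8}))/(t-s)$.
- On $[0,T^{3/4}]$, both $q_{t-s}[u(s)]$ and $\mu(s)/(t-s)$ are $O(1/T)$.

Adding the three contributions gives (5.1). ∎

To invert (5.1) we use a case of the classical positivity of resolvents of log-convex kernels [M].

**Lemma 5.2.** *Let $A,N>0$, and let $e$ be bounded and measurable on $[0,T]$. If*
$$Ae(t)+\int_0^t\frac{e(s)}{N+t-s}\,ds=f(t)\qquad(0\le t\le T),$$
*then $\sup|e|\le2\sup|f|/A$.*

*Proof.* Let $K(t)=1/(A(N+t))$, and let $r$ be the smooth solution of the Volterra equation $r=K-K*r$. Then $Ae=f-r*f$, and
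$$\frac{r(t)}{K(t)}=1-\int_0^t\frac{N+t}{N+t-s}\,r(s)\,ds .$$
We have $r(0)>0$. At a first zero $t_0$ of $r$, the right side would have derivative $\int_0^{t_0}s(N+t_0-s)^{-2}r(s)\,ds>0$, which is impossible. So $r>0$. The same formula then gives $\int_0^tr\le1$. ∎

**Lemma 5.3.** *For $0\le\sigma\le T/6$,*
$$|\mu(T)-\mu(T-\sigma)|\le\frac{C\sigma}{TL}+CT^{-1/9}.$$

*Proof.* Set $\mu=0$ on $(-\infty,0]$, $d(t)=\mu(t)-\mu(t-\sigma)$ and $A=\log N=L/2$. Let $t\in[T/2,T]$.

Since $F$ increases and $F(t)/t$ decreases, $|F(t)-F(t-\sigma)|\le C\sigma/T$. The function $\mu\mapsto\mu(\log(4N/\mu)-\gamma)$ has derivative $A+o(L)$ on the relevant range. Subtracting (5.1) at $t-\sigma$ from (5.1) at $t$ gives
$$(A+o(L))\,d(t)+\int_0^{t-N}\frac{d(s)}{t-s}\,ds=O(\sigma/T+T^{-1/9}).$$

Multiply by $\omega(t)=(t/T-\frac12)_+$ and put $e=\omega d$. Moving $\omega$ inside the integral produces the term $\int\kappa(s)d(s)\,ds$, where
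$$\kappa(s)=\frac{\omega(t)-\omega(s)}{t-s}\,\mathbf 1_{[0,t-N]}(s).$$
By convexity of $\omega$, the quotient is monotone in $s$ with values in $[0,1/T]$. So $\kappa$ has total variation at most $2/T$, and
$$\Big|\int\kappa(s)d(s)\,ds\Big|=\Big|\int(\kappa(s)-\kappa(s+\sigma))\mu(s)\,ds\Big|\le C\sigma/T .$$
The kernels $\tau^{-1}\mathbf 1_{\tau>N}$ and $(N+\tau)^{-1}$ differ by $2\log2$ in $L^1(0,\infty)$. Hence
$$\Big|Ae(t)+\int_0^t\frac{e(s)}{N+t-s}\,ds\Big|\le C(\sigma/T+T^{-1/9})+o(L)\sup|e| .$$
For $t\le T/2$ the left side vanishes. Apply Lemma 5.2, absorb the last term, and use $d(T)=2e(T)$. ∎

**Proof of Theorem 1(b).** At $t=T$, equation (5.1) reads
$$\frac1{8\pi}=\mu(T)\Big(\log\frac{4T}{\mu(T)}-\gamma\Big)+\mathcal I+O(T^{-1/9}),\qquad\mathcal I=\int_0^{1-N/T}\frac{\mu(rT)-\mu(T)}{1-r}\,dr. \tag{5.4}$$
We estimate $\mathcal I$ three times. Each conclusion holds for all normalized solutions, so by scaling it also applies at earlier times.

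First, Lemma 5.3 and $\mu\le C$ give $\mathcal I=O(1)$, so $\mu(T)\le C/L$. Applied at time $s\in[\sqrt T,T]$, this gives $\mu(s)\le CV(s)/L(s)\le C/L$.

Second, this bound and Lemma 5.3 give $\mathcal I=O(1/L)$. Since $|\log\mu(T)|=o(L)$, (5.4) yields $\mu(T)\asymp1/L$, and then
$$8\pi\mu(T)=\frac{1+O(1/L)}{L+\log L}. \tag{5.5}$$

Third, apply (5.5) at time $rT$, for $1/L\le r\le1$. There $L+\log r\le L(rT)\le L$, so
$$\frac{\mu(rT)}{\mu(T)}=V(rT)+O\Big(\frac{1+|\log r|}L\Big).$$
Use this in $\mathcal I/\mu(T)$ for $1/L\le r\le1-1/L$. The range $r<1/L$ contributes $O(1/L)$, by the upper bounds on $\mu$. The range $r>1-1/L$ contributes $O(1/L)$, by Lemma 5.3. The integrand of $H$ lies in $[0,1]$, so
$$\mathcal I/\mu(T)=-H(T)+O(\log L/L).$$
Divide (5.4) by $\mu(T)$. By (5.5), $\log(1/\mu(T))=\log(8\pi L)+O(\log L/L)$. This gives (1.3). ∎

## 6. Proofs of the corollaries

Constants may now depend on $u_0$. By Lemma 2.2 at $s=0$, the disc of radius $R_0\sqrt{V(t)}$ about $a(t)$ carries mass at least $7\pi$ of $u_0$ for large $t$. Hence
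$$|a(t)|\le C\big(1+\sqrt{V(t)}\big). \tag{6.1}$$
By minimality, $\int u_0(x)(x-a)g_t(x-a)\,dx=0$ at $a=a(t)$. So if $u_0$ has a finite moment of order $1+\theta$, with $0<\theta\le1$, then
$$8\pi|x_c-a|\le\int u_0|x-a|\,h_t(x-a)\le t^{-\theta/2}\int u_0|x-a|^{1+\theta}. \tag{6.2}$$

**Proof of Corollary 2.** We have $V\le I$, so (6.1) and (6.2) give $|a(t)-x_c|\le Ct^{-1/2}$. Since $I\le\int u_0|x-a|^2$,
$$0\le I-V(t)\le\int u_0|x-a|^2\min(1,|x-a|^2/t)\longrightarrow0 .$$
By dominated convergence, $H(t)\to0$. Theorem 1 now gives (1.2), and gives (1.4) with $V(t)$ in place of $I$ on the left.

We have $\min(1,r^2/t)\log t\le C\log(2+r)$ for $t\ge2$. Under the extra hypothesis, dominated convergence therefore gives $I-V(t)=o(1/\log t)$. This proves (1.4).

On $|x|\le t^{1/5}$ we have $U_{\lambda,\xi}\ge ct^{-4/5}/\log t$. Also $|\xi-x_c|/\lambda\to0$. The $L^\infty$ bound in (1.2) then gives the convergence of the ratio. ∎

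**Proof of Corollary 3.** Let $n(r)=\int_{|x|^2>r}u_0$ and $V_0(t)=\int u_0\phi_t$. Then
$$V_0(t)=\int_0^\infty e^{-r/4t}n(r)\,dr,\qquad m(R)=\int_0^{R^2}n(r)\,dr,\qquad V_0(t)\asymp m(\sqrt t).$$

If the second moment is finite, $V$ and $V_0$ are both bounded. Otherwise $V_0\to\infty$, and we claim that $V\sim V_0$. The function $\sqrt{\phi_t}$ is 1-Lipschitz. So for fixed $R$ and large $t$, Minkowski's inequality on $|x|>R$ gives
$$(V_0-8\pi R^2)^{1/2}\le\sqrt V+|a|\,n(R^2)^{1/2}.$$
Use (6.1), let $t\to\infty$, and then let $R\to\infty$. Since $V\le V_0$, the claim follows.

By (1.3), $8\pi\lambda^2\sim V/(\log t-\log V)$. Suppose $V_0(t_k)/\log t_k\to8\pi\kappa\in[0,\infty]$ along a sequence $t_k\to\infty$. If $\kappa<\infty$, then $\log V(t_k)=o(\log t_k)$. If $\kappa=\infty$, then $0<L(t_k)\le\log t_k$ for large $k$. In both cases $\lambda(t_k)^2\to\kappa$.

So $\lambda^2$ and $V_0/(8\pi\log t)$ have the same limit points in $[0,\infty]$. This proves statements 1–3.

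Karamata's Tauberian theorem [F, XIII.5] says that, for $n\ge0$ and $c>0$, $\int_0^\infty e^{-r/\tau}n(r)\,dr\sim c\log\tau$ if and only if $\int_0^rn\sim c\log r$. Hence $\lambda\to\ell\in(0,\infty)$ if and only if $m(R)\sim16\pi\ell^2\log R$. In that case $n(r)=O(\log r/r)$, so $u_0$ has a finite moment of order $3/2$. Then (6.1) and (6.2) give $a(t)\to x_c$. With Theorem 1(a), this proves statement 4.

In statement 5, $n(r)\sim Ar^{-\alpha/2}$. So $V\sim A\,\Gamma(1-\alpha/2)(4t)^{1-\alpha/2}$ and $L\sim\frac\alpha2\log t$, and (1.3) applies. ∎

## References

[BCC] A. Blanchet, E. Carlen, J. A. Carrillo, *Functional inequalities, thick tails and asymptotics for the critical mass Patlak–Keller–Segel model*, J. Funct. Anal. 262 (2012).

[BCM] A. Blanchet, J. A. Carrillo, N. Masmoudi, *Infinite time aggregation for the critical Patlak–Keller–Segel model in $\mathbb R^2$*, Comm. Pure Appl. Math. 61 (2008).

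[BC1] F. Buseghin, C. Collot, *Determination of the long-time dynamics for the 2D Keller–Segel equation at critical mass*, arXiv:2606.20866.

[BC2] F. Buseghin, C. Collot, *Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller–Segel system*, arXiv:2606.20870.

[C] E. Carlen, *Stability for the logarithmic Hardy–Littlewood–Sobolev inequality with application to the Keller–Segel system*, arXiv:2312.00614.

[CF] E. Carlen, A. Figalli, *Stability for a GNS inequality and the Log-HLS inequality, with application to the critical mass Keller–Segel equation*, Duke Math. J. 162 (2013).

[CS] P.-H. Chavanis, C. Sire, *Virial theorem and dynamical evolution of self-gravitating Brownian particles in an unbounded domain. I*, Phys. Rev. E 73 (2006).

[CW] K. S. Chou, T. Y. H. Wan, *Asymptotic radial symmetry for solutions of $\Delta u+e^u=0$ in a punctured disc*, Pacific J. Math. 163 (1994).

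[DDDMW] J. Dávila, M. del Pino, J. Dolbeault, M. Musso, J. Wei, *Existence and stability of infinite time blow-up in the Keller–Segel system*, Arch. Ration. Mech. Anal. 248 (2024); arXiv:1911.12417.

[F] W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, Wiley, 1971.

[GM] T.-E. Ghoul, N. Masmoudi, *Minimal mass blowup solutions for the Patlak–Keller–Segel equation*, Comm. Pure Appl. Math. 71 (2018).

[LNY1] J. López-Gómez, T. Nagai, T. Yamada, *The basin of attraction of the steady-states for a chemotaxis model in $\mathbb R^2$ with critical mass*, Arch. Ration. Mech. Anal. 207 (2013).

[LNY2] J. López-Gómez, T. Nagai, T. Yamada, *Non-trivial ω-limit sets and oscillating solutions in a chemotaxis model in $\mathbb R^2$ with critical mass*, J. Funct. Anal. 266 (2014).

[M] R. K. Miller, *On Volterra integral equations with nonnegative integrable resolvents*, J. Math. Anal. Appl. 22 (1968).

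[NS] Y. Naito, T. Senba, *Bounded and unbounded oscillating solutions to a parabolic-elliptic system in two dimensional space*, Commun. Pure Appl. Anal. 12 (2013).

[NY] T. Nagai, T. Yamada, *Boundedness of solutions to a parabolic-elliptic Keller–Segel equation in $\mathbb R^2$ with critical mass*, Adv. Nonlinear Stud. 18 (2018).

[W] D. Wei, *Global well-posedness and blow-up for the 2-D Patlak–Keller–Segel equation*, J. Funct. Anal. 274 (2018).
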